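\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Tg}{\mathcal T_g}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}

\title{The period map at surfaces of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study three questions about a closed Riemann surface of large genus:

-- how strongly the period map contracts the Teichm\"uller metric;

-- whether its second fundamental form vanishes in some direction;

-- whether quadratic differentials are sums of squares of abelian
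differentials with control of the norms.

\noindent For a class of expander surfaces that includes random surfaces we
answer them by estimates independent of the genus. It follows that the
general curve of sufficiently large genus has no asymptotic directions.
\end{abstract}

\maketitle

\section{Introduction}

Let $X=\D/\Gamma$ be a closed Riemann surface of genus $g\ge2$, and let
$\rho\,|dz|$ be its metric of curvature $-1$. We write $\lambda_1(X)$ for the
first positive eigenvalue of the Laplacian and $\sys X$ for the length of the
shortest closed geodesic. A product of differentials of total type $(1,1)$ is
always integrated against $dx\,dy$ in a local coordinate $z=x+iy$. The space
$\Omega(X)$ of holomorphic $1$-forms and the space $Q(X)$ of holomorphic
quadratic differentials carry the norms
$$
\|\omega\|^2=\int_X|\omega|^2,\qquad \|q\|_1=\int_X|q|.
$$

A tangent vector $\zeta$ to the Teichm\"uller space $\Tg$ at $X$ is a
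functional $q\mapsto\int\mu q$ on $Q(X)$, where $\mu$ is a bounded Beltrami
differential. We write $\zeta=[\mu]$. The norm $\|\zeta\|_T$ of this
functional is the {\it Teichm\"uller norm}; it equals the least value of
$\|\mu\|_\infty$ over all representatives. Every $\zeta$ has a unique
{\it harmonic} representative $\mu_\zeta=\bar\phi\rho^{-2}$, $\phi\in Q(X)$,
and the Weil--Petersson norm is given by
$\|\zeta\|_{WP}^2=\int|\mu_\zeta|^2\rho^2$. See \cite{IT} for these facts.

We now describe the three questions and what is known about them.

\subsection{The differential of the period map}
The period map sends a marked surface to the subspace of
$H^1(X,\mathbb C)=\Omega(X)\oplus\overline{\Omega(X)}$ formed by the classes of
its holomorphic $1$-forms. This subspace is the graph of a strict contraction
from $\Omega(X)$ to $\overline{\Omega(X)}$, which we regard as a symmetric
bilinear form $Z$ on $\Omega(X)$. In this way the Siegel space becomes the
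open unit ball of the space of symmetric forms with the operator norm
$\|\cdot\|$, and $X$ is sent to $0$. At the origin the Kobayashi metric is the
operator norm. Siegel's Riemannian metric, suitably normalized, is the
Hilbert--Schmidt norm $\|\cdot\|_{HS}$.

By Rauch's formula, the differential of the period map takes $\zeta=[\mu]$ to
the Hankel form with symbol $\mu$,
$$
A_\zeta(\alpha,\beta)=A_\mu(\alpha,\beta)=\int_X\mu\,\alpha\beta,
\qquad \alpha,\beta\in\Omega(X).
$$
Let $\Hh(X)$ be the space of all such forms. Clearly
$\|A_\zeta\|\le\|\zeta\|_T$. McMullen \cite{McM} studied the case of equality
and the behaviour of this inequality in finite covers. Our first question
concerns the opposite estimate: {\it for which surfaces is
$\|\zeta\|_T\le C\|A_\zeta\|$ with $C$ independent of the genus?}

\subsection{Asymptotic directions}
The second differential of the period map at $X$ is independent of the
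holomorphic coordinates on $\Tg$ if it is taken modulo $\Hh(X)$. Put
$$
\II(\zeta,\zeta)=D^2Z(\zeta,\zeta)\bmod\Hh(X),\qquad
\|\II(\zeta,\zeta)\|=\dist\big(D^2Z(\zeta,\zeta),\Hh(X)\big),
$$
where the distance is measured in the operator norm. The map $Z\mapsto-Z$ is
an isometry of Siegel's metric, so the Christoffel symbols vanish at the
origin. Hence at a non-hyperelliptic surface, where the period map is an
immersion, $\II$ is its second fundamental form. A vector $\zeta\ne0$ is an
{\it asymptotic direction} if $\II(\zeta,\zeta)=0$.

Interest in these directions comes from the Coleman--Oort conjecture, see
\cite{MO}. It predicts that for large $g$ no Shimura subvariety of positive
dimension is generically contained in the locus of Jacobians. Such a
subvariety is totally geodesic, and so its tangent directions are asymptotic.
The form $\II$ was computed by Colombo, Pirola and Tortora \cite{CPT}.
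Colombo, Frediani and Ghigi \cite{CFG} expressed it through multiplication by
a bidifferential with a double pole on the diagonal. This led to upper bounds,
linear in $g$, for the dimension of totally geodesic submanifolds
\cite{CFG,FP}.

Asymptotic directions are the common zeros of $(g-2)(g-3)/2$ quadrics in
$\mathbb P^{3g-4}$. They therefore exist on every curve of genus at most $9$,
and the same count suggests that they should usually be absent for large $g$.
Colombo, Frediani and Pirola \cite{CFP} found examples on special curves of
every genus $g\ge4$. They also proved that $\zeta$ is not asymptotic if the
rank of $A_\zeta$ is less than the Clifford index of $X$, and obtained partial
results when the two are equal. The Clifford index is at most $(g-1)/2$, so
these results do not reach the ranks between $g/2$ and $g$. This leaves our
second question: {\it is the general curve of large genus free of asymptotic
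directions?}

\subsection{Products of abelian differentials}
Max Noether's theorem says that on a non-hyperelliptic surface the products
of elements of $\Omega(X)$ span $Q(X)$. It gives no bound for the size of the
factors. The third question is: {\it when can every $q\in Q(X)$ be written as}
\begin{equation}\label{fact}
q=\sum_{j=1}^g\omega_j^2,\qquad \omega_j\in\Omega(X),\qquad
\sum_{j=1}^g\|\omega_j\|^2\le C\|q\|_1,
\end{equation}
{\it with $C$ independent of the genus?}

This is the dual form of the first question. The same duality connects weak
factorization with the existence of bounded symbols for Hankel operators
\cite{CRW} and for truncated Toeplitz operators \cite{BBK}. It is also the
link to the second question. To detect $\II(\zeta,\zeta)$ one needs a quadratic
relation between abelian differentials. If (\ref{fact}) holds, then an
approximate relation is enough, and approximate relations can be brought in
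from a plane domain.

\section{Main results}

We begin with the answer to the question on asymptotic directions.

\begin{Thm}\label{general}
There is $g_0$ such that for every $g\ge g_0$ the general curve of genus $g$
has no asymptotic directions. More precisely, in the non-hyperelliptic part of
$\Tg$ the surfaces that have one form a closed nowhere dense real-analytic
subset of measure zero.
\end{Thm}

We deduce this from estimates on an explicit class of surfaces. For
$\delta,s,R>0$ let $\E(\delta,s,R)$ consist of the closed surfaces
$X=\D/\Gamma$, of any genus, with the following properties:

\smallskip
(a) $\lambda_1(X)\ge\delta$ and $\sys X\ge s$;

(b) for every $z\in\D$, the elements of $\Gamma$ that move $z$ by a hyperbolic
distance at most $R$ generate a cyclic, possibly trivial, group.
\smallskip

\noindent The class decreases as $R$ grows. Condition (b) is automatic if
$\sys X>R$.

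\begin{Thm}\label{first}
For all $\delta,s>0$ there are $R$ and $C$ such that the following holds for
every $X\in\E(\delta,s,R)$.

$1)$ Every tangent vector satisfies
$\|\zeta\|_T\le\|\mu_\zeta\|_\infty\le C\|A_\zeta\|$.

$2)$ Every $q\in Q(X)$ has a representation $(\ref{fact})$.
\end{Thm}

At the same surfaces the locus of Jacobians is curved by a definite amount in
every direction.

\begin{Thm}\label{second}
For all $\delta,s>0$ there are $R$ and $c>0$ such that for every
$X\in\E(\delta,s,R)$ and every tangent vector $\zeta$ at $X$,
$$
c\,\|\zeta\|_T^2\le\|\II(\zeta,\zeta)\|\le2\|\zeta\|_T^2 .
$$
\end{Thm}

Some restriction on $X$ is needed in both theorems. The first fails on
hyperelliptic surfaces of genus $g\ge3$, and the second fails in the examples
of \cite{CFP}. When the systole is large, the constants become absolute, and
Siegel's metric is nearly proportional to the Weil--Petersson metric.

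\begin{Thm}\label{thick}
For all $\delta,\varepsilon>0$ there is $R$ such that, if
$\lambda_1(X)\ge\delta$ and $\sys X>R$, then for every $\zeta$

$1)$ $\|\zeta\|_T\le(3+\varepsilon)\|A_\zeta\|$;

$2)$ $\|\zeta\|_T^2\le10\,\|\II(\zeta,\zeta)\|$;

$3)$ $(1-\varepsilon)\|\zeta\|_{WP}^2\le12\pi\|A_\zeta\|_{HS}^2
\le(1+\varepsilon)\|\zeta\|_{WP}^2$.
\end{Thm}

The counterpart of 1) for the disk is the linearization of the classical bound
for the Schwarzian derivative by the Grunsky norm. The counterpart of 3) is an
exact identity for the universal period map, see \cite{NS,TT}. On the moduli
space the two K\"ahler forms in 3) differ by an exact form \cite{ZT};
assertion 3) compares them at a given point.

Theorems \ref{first} and \ref{second} also describe the period map on a ball
whose radius does not depend on the genus.

\begin{Cor}\label{geod}
For all $\delta,s>0$ there are $R,r,c>0$ with the following property. If
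$X\in\E(\delta,s,R)$ and $X'$ is at Teichm\"uller distance $d\le r$ from $X$,
then
$$
\|Z(X')\|\ge cd,\qquad \dist\big(Z(X'),\Hh(X)\big)\ge cd^2 .
$$
No nonconstant geodesic arc of the Siegel space through the Jacobian of $X$
lies in the locus of Jacobians. In particular, this Jacobian belongs to no
Shimura subvariety of positive dimension contained in the closure of that
locus.
\end{Cor}

Finally, our hypotheses hold for most surfaces. Let $\mathbb P_g$ be the
normalized Weil--Petersson measure on the moduli space.

\begin{Cor}\label{random}
For every $\varepsilon>0$ there is $C$ such that, for all large $g$, with
$\mathbb P_g$-probability at least $1-\varepsilon$ every $q\in Q(X)$ has a
representation $(\ref{fact})$ and every $\zeta$ satisfies
$$
\|\zeta\|_T\le C\|A_\zeta\|,\qquad \|\zeta\|_T^2\le C\|\II(\zeta,\zeta)\| .
$$
\end{Cor}

The proofs use compactness and give no numerical value of $g_0$. They do not
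decide whether $g_0=10$ is admissible. Nor do they settle the Coleman--Oort
conjecture, since a Shimura subvariety might avoid our classes of surfaces.

\section{The forms $A_\mu$ and $B_\mu$}\label{forms}

By the Hodge decomposition, a square integrable $(0,1)$-form on $X$ is an
orthogonal sum $\bar\eta+\bar\partial u$ with $\eta\in\Omega(X)$ and
$u\in W^{1,2}(X)$. The {\it Beurling transform} of $X$ is defined by
$$
S(\bar\eta+\bar\partial u)=\partial u .
$$
Since $\|\partial u\|=\|\bar\partial u\|$, it is a contraction. Put
$$
B_\mu(\alpha,\beta)=\int_X\mu\,\alpha\,S(\mu\beta),\qquad
\alpha,\beta\in\Omega(X).
$$
Then $\|B_\mu\|\le\|\mu\|_\infty^2$. For $\|\mu\|_\infty<1$ let $X_\mu$ be the
surface whose $(1,0)$-forms are the multiples of $dz+\mu\,d\bar z$. The next
proposition is a version of the formula of \cite{CPT}. We prove it in order to
fix the normalization.

\begin{Prop}\label{expansion}
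If $\|\mu\|_\infty=k<1$, then
\begin{equation}\label{taylor}
\|Z(X_\mu)-A_\mu-B_\mu\|\le\frac{k^3}{1-k}.
\end{equation}
For any bounded representative $\mu$ of $\zeta$ we have
$\|\II(\zeta,\zeta)\|=2\dist(B_\mu,\Hh(X))$.
\end{Prop}

\begin{proof}
For $\beta\in\Omega(X)$ put $\psi=(I-S\mu)^{-1}\beta$ and write
$\mu\psi=\bar\eta+\bar\partial u$. Then $\psi=\beta+\partial u$, and
$$
\psi+\mu\psi=\beta+\bar\eta+du .
$$
This is a closed square integrable form of type $(1,0)$ on $X_\mu$, so it is
holomorphic there. Its class is $\beta+\bar\eta$. Consequently,
$$
Z(X_\mu)(\alpha,\beta)=\int_X\alpha\bar\eta
=\int_X\alpha\,\mu\,(I-S\mu)^{-1}\beta ,
$$
and the Neumann series gives (\ref{taylor}).

For a bounded $\mu$, the map $t\mapsto X_{t\mu}$ is a holomorphic curve in
$\Tg$ with tangent vector $\zeta=[\mu]$ at $t=0$. By (\ref{taylor}), the second
derivative of $Z(X_{t\mu})$ at $0$ is $2B_\mu$. By the chain rule, it differs
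from $D^2Z(\zeta,\zeta)$ by an element of $\Hh(X)$.
\end{proof}

\begin{Prop}\label{duality}
For given $X$ and $C$, the inequality $\|\zeta\|_T\le C\|A_\zeta\|$ holds for
all $\zeta$ if and only if every $q\in Q(X)$ has a representation
$(\ref{fact})$.
\end{Prop}

\begin{proof}
Give the symmetric tensors in $\Omega(X)\otimes\Omega(X)$ the trace norm. The
dual space is the space of symmetric forms with the operator norm. The adjoint
of the multiplication map into $Q(X)$ is $\zeta\mapsto A_\zeta$. By the
Hahn--Banach theorem, the stated inequality holds if and only if each $q$ is
the image of a tensor of norm at most $C\|q\|_1$. By Takagi's factorization, a
symmetric tensor equals $\sum_{j=1}^g\omega_j\otimes\omega_j$ with orthogonal
$\omega_j$, and its norm is then $\sum\|\omega_j\|^2$. For arbitrary $\omega_j$
the norm is at most this sum.
\end{proof}

We need the same forms on a {\it model domain} $Y$, by which we mean the disk
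$\D$ or an annulus $\{a^{-1}<|z|<a\}$, $1<a<\infty$. Let $\Omega(Y)$ be the
space of holomorphic functions in $L^2(Y)=L^2(Y,dx\,dy)$. Let $\mathcal P(Y)$
be the algebra of polynomials if $Y=\D$, and of Laurent polynomials otherwise.
By Weyl's lemma, $\overline{\Omega(Y)}$ is the orthogonal complement of
$\{u_{\bar z}:u\in C_c^\infty(Y)\}$; here the bar denotes complex conjugation.
Hence there is a unique contraction $S_Y$ on $L^2(Y)$ that takes $u_{\bar z}$
to $u_z$ for these $u$ and vanishes on $\overline{\Omega(Y)}$. For
$\mu\in L^\infty(Y)$ and $f,h\in\Omega(Y)$ put
$$
A^Y_\mu(f,h)=\int_Y\mu fh,\qquad B^Y_\mu(f,h)=\int_Y\mu f\,S_Y(\mu h).
$$
The expression
$$
D_\mu(f,h)=B^Y_\mu(z^2f,h)-2B^Y_\mu(zf,zh)+B^Y_\mu(f,z^2h)
$$
would vanish identically if $B^Y_\mu$ were a Hankel form. As in \cite{CFG}, we
compute it by cancelling the double pole of the kernel.

\begin{Lem}\label{model}
Let $\mu\in L^\infty(Y)$, and suppose that the functional
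$\ell(f)=\int_Y\mu f$ is not zero on $\mathcal P(Y)$. Then $D_\mu(f,h)\ne0$
for some $f,h\in\mathcal P(Y)$. If $Y=\D$, then
\begin{equation}\label{disk}
D_\mu(f,h)=-\frac1\pi\,\ell(f)\,\ell(h),\qquad f,h\in\mathcal P(\D).
\end{equation}
\end{Lem}

\begin{proof}
The planar Beurling transform
$$
Tv(z)=-\frac1\pi\,\mathrm{p.v.}\!\int\frac{v(w)}{(z-w)^2}
$$
takes $u_{\bar z}$ to $u_z$ whenever $\nabla u\in L^2(\mathbb C)$. We extend
functions on $Y$ by zero and restrict the result to $Y$. Then $S_Y=T-TP$,
where $P$ is the orthogonal projection onto $\overline{\Omega(Y)}$.

Let $Y=\D$. For $j\ge1$ take $u=\bar z^j/j$ in $\D$ and $u=z^{-j}/j$ outside.
This shows that $T(\bar z^{j-1})=0$ in $\D$, so $TP=0$.

Let $Y$ be an annulus. On $Y$ put $u=(\bar z^j-a^{-2|j|}z^{-j})/j$ for
$j\ne0$, and $u=2\log(|z|/a)$ for $j=0$. In each case $u$ extends continuously
by zero to one component of the complement of $Y$, and by a bounded
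holomorphic multiple of $z^{-j}$ to the other. Therefore
$$
T(\bar z^{j-1})=a^{-2|j|}z^{-j-1}\quad\text{in }Y,\qquad j\in\Z .
$$
The functions $\bar z^{j-1}$ form an orthogonal basis of
$\overline{\Omega(Y)}$. Their squared norms are
$N_j=\pi(a^{2j}-a^{-2j})/j$ for $j\ne0$ and $N_0=4\pi\log a$. Thus $TP$ has
the kernel
\begin{equation}\label{kernel}
E(z,w)=\sum_{j\in\Z}\frac{a^{-2|j|}}{N_j}\,z^{-j-1}w^{j-1},
\qquad \frac{a^{-2|j|}}{N_j}=O\big((1+|j|)\,a^{-4|j|}\big).
\end{equation}

Put $E=0$ in the case of the disk. The truncated singular integrals defining
$T$ converge in $L^2$, so in both cases
\begin{equation}\label{double}
D_\mu(f,h)=\int_Y\!\int_Y\mu(z)\mu(w)f(z)h(w)\,\Phi(z,w),\qquad
\Phi=-\frac1\pi-(z-w)^2E .
\end{equation}
This proves (\ref{disk}), and with it the lemma for the disk.

For the annulus, let $W$ be the Banach algebra of the series $\sum c_jz^j$
with the norm $\sum|c_j|a^{|j|}<\infty$. The functional $\ell$ is continuous on
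$W$, and $\mathcal P(Y)$ is dense in $W$. By (\ref{kernel}),
$$
\Phi(z,w)=\sum_iu_i(z)v_i(w),\qquad \sum_i\|u_i\|_W\|v_i\|_W<\infty,\qquad
\sum_iu_iv_i=-\frac1\pi .
$$
Suppose that $D_\mu$ vanishes on $\mathcal P(Y)\times\mathcal P(Y)$. Then
(\ref{double}) gives
\begin{equation}\label{zero}
\sum_i\ell(fu_i)\,\ell(hv_i)=0,\qquad f,h\in W .
\end{equation}
The set $J=\{u\in W:\ell(fu)=0\text{ for all }f\in W\}$ is an ideal, and
$1\notin J$ because $\ell\ne0$. Hence some character $\chi$ of $W$ vanishes on
$J$. By (\ref{zero}) we have $\sum\ell(hv_i)u_i\in J$, so
$\sum\chi(u_i)\ell(hv_i)=0$ for all $h\in W$. This means that
$\sum\chi(u_i)v_i\in J$. Applying $\chi$ once more, we get
$\chi(\sum u_iv_i)=0$, which is impossible.
\end{proof}

\section{Expanders: convergence in $L^2$}\label{limits}

In this section $\delta$ and $s$ are fixed, $X_n\in\E(\delta,s,R_n)$ with
$R_n\to\infty$, and $\mu_n$ is a harmonic Beltrami differential on $X_n$ with
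$\|\mu_n\|_\infty=1$. We write $\rho_n$ and $S_n$ for the hyperbolic density
and the Beurling transform of $X_n$. We look at $X_n$ from a point where
$|\mu_n|$ is largest.

\begin{Lem}\label{geometry}
After passing to a subsequence, one can find a model domain $Y$ with
hyperbolic density $\rho$, and open sets $V_n\subset Y$ conformally identified
with open subsets of $X_n$, such that:

$1)$ each compact subset of $Y$ lies in $V_n$ for all large $n$, and
$\rho_n\to\rho$ locally uniformly;

$2)$ $\mu_n\to\mu$ locally uniformly, where $|\mu|\le1$ and
$\int_Y\mu f\ne0$ for some $f\in\mathcal P(Y)$.

\noindent If $\sys X_n\to\infty$, one can take $Y=\D$, and then
\begin{equation}\label{third}
\rho_n(0)=2,\qquad|\mu(0)|=1,\qquad\int_\D\mu=\frac\pi3\,\mu(0).
\end{equation}
\end{Lem}

\begin{proof}
Write $X_n=\D/\Gamma_n$ so that $|\mu_n|=1$ at the image of $0$. Let $D_n$ be
the least distance by which a nontrivial element of $\Gamma_n$ moves $0$. We
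may assume that $D_n$ either tends to infinity or is bounded. In the first
case let $Y=\D$ and $p_n=p=0$, and let $V_n$ be the open hyperbolic disk of
radius $D_n/2$ about $0$. Then 1) holds with $\rho_n=\rho$.

In the second case let $G_n$ be the group in condition (b) for $z=0$ and
$R=R_n$. For large $n$ it is infinite cyclic, and the translation length $l_n$
of its generator satisfies $s\le l_n\le D_n$. A hyperbolic isometry of
translation length $l$ moves a point at distance $r$ from its axis by the
amount $d$ given by $\sinh(d/2)=\cosh r\,\sinh(l/2)$. Hence the distance from
$0$ to the axis of $G_n$ is bounded. Identify $\D/G_n$ with the annulus
$Y_n=\{a_n^{-1}<|z|<a_n\}$, where $\log a_n=\pi^2/l_n$. Its hyperbolic density
is
$$
\rho_n(z)=\frac{\pi}{2|z|\log a_n}\,
\sec\Big(\frac{\pi\log|z|}{2\log a_n}\Big).
$$
The image $p_n\in Y_n$ of $0$ stays within a bounded hyperbolic distance of
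the unit circle. So we may assume that $a_n\to a\in(1,\infty)$ and
$p_n\to p\in Y=\{a^{-1}<|z|<a\}$.

The covering $Y_n\to X_n$ is injective on the open ball $U_n$ of radius
$R_n/2$ about $p_n$. Indeed, if $z$ and $\gamma z$ are both at distance less
than $R_n/2$ from $0$, with $\gamma\in\Gamma_n$, then $\gamma$ moves $0$ by
less than $R_n$, and so $\gamma\in G_n$. Thus 1) holds with $V_n=U_n\cap Y$.

In both cases $\mu_n=\bar\phi_n\rho_n^{-2}$ on $V_n$, where $\phi_n$ is
holomorphic and $|\phi_n|\le\rho_n^2$. By Montel's theorem we may assume that
$\phi_n\to\phi$ locally uniformly. Then $\mu=\bar\phi\rho^{-2}$ satisfies
$|\mu|\le1=|\mu(p)|$. Write $\phi=\sum c_jz^j$ and choose $j$ with $c_j\ne0$.
As $\rho$ is radial, integration over circles gives
$$
\int_Y\mu z^j=\bar c_j\int_Y|z|^{2j}\rho^{-2}\ne0 .
$$
For $Y=\D$ we have $\rho=2/(1-|z|^2)$, and the case $j=0$ gives (\ref{third}).
\end{proof}

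We keep this subsequence. For $f\in L^2(Y)$ let $\iota_nf$ be the form on
$X_n$ equal to $f\,dz$ on $V_n$ and to zero elsewhere. Define $\iota_n'f$ in
the same way with $f\,d\bar z$. These maps are contractions, and
$\|\iota_nf\|\to\|f\|$. Let $\omega_n(f)$ be the orthogonal projection of
$\iota_nf$ onto $\Omega(X_n)$.

The next lemma is the only place where the spectral gap enters the estimates.
Its first part is of the same kind as the theorems of Kazhdan and Rhodes on
Bergman kernels in towers of covers, see \cite{Rh,McM}. A spectral gap is used
to control a second variation of the Hodge norm in \cite{MT}.

\begin{Lem}\label{converge}
$1)$ If $f\in\Omega(Y)$, then $\|\omega_n(f)-\iota_nf\|\to0$.

$2)$ If $v\in L^2(Y)$, then $\|S_n\iota_n'v-\iota_nS_Yv\|\to0$.

$3)$ If $f,h\in\Omega(Y)$, then
$$
A_{\mu_n}\big(\omega_n(f),\omega_n(h)\big)\to A^Y_\mu(f,h),\qquad
B_{\mu_n}\big(\omega_n(f),\omega_n(h)\big)\to B^Y_\mu(f,h).
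$$
\end{Lem}

\begin{proof}
1) Write $\iota_nf=\omega_n(f)+\partial u_n$, where $u_n\in W^{1,2}(X_n)$ has
mean zero with respect to the hyperbolic area. The two terms are orthogonal,
so
$$
\delta\int_{X_n}|u_n|^2\rho_n^2\le\int_{X_n}|\nabla u_n|^2
=4\|\partial u_n\|^2\le4\|f\|^2 .
$$
Any subsequence therefore has a further subsequence along which $u_n$
converges weakly in $W^{1,2}_{\rm loc}(Y)$ to a function $u$ with
$u\rho\in L^2(Y)$ and $\nabla u\in L^2(Y)$.

The hyperbolic metric of $Y$ is complete. Hence there are compactly supported
Lipschitz functions $0\le\chi_m\le1$ with $\chi_m\to1$ pointwise and
$|\nabla\chi_m|\le\rho/m$. Since $f$ is holomorphic,
$\int_Y\bar f\,(\chi_mu)_z=0$. Letting $m\to\infty$ we obtain
$\int_Y\bar f\,u_z=0$. The functions $(u_n)_z$, restricted to $V_n$ and
extended by zero, are bounded in $L^2(Y)$ and converge weakly to $u_z$. Thus
along our subsequence
$$
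\|\partial u_n\|^2=\langle\partial u_n,\iota_nf\rangle
=\int_{V_n}\bar f\,(u_n)_z\to0 .
$$
It follows that the whole sequence $\|\partial u_n\|$ tends to zero.

2) All the operators are contractions, so it suffices to consider a set of
functions $v$ with dense span. If $v=u_{\bar z}$ with $u\in C_c^\infty(Y)$,
both terms equal $\partial u$ for large $n$. If $v=\bar f$ with
$f\in\Omega(Y)$, then $S_Yv=0$. In this case $S_n$ annihilates
$\overline{\omega_n(f)}$, and so
$\|S_n\iota_n'v\|\le\|\iota_nf-\omega_n(f)\|\to0$.

3) By 1) and dominated convergence,
$\|\mu_n\omega_n(f)-\iota_n'(\mu f)\|\to0$, and likewise for $h$. By 2),
$\|S_n(\mu_n\omega_n(h))-\iota_nS_Y(\mu h)\|\to0$. It remains to note that
$\int_{X_n}\iota_n'v\cdot\iota_nw\to\int_Yvw$ for all $v,w\in L^2(Y)$.
\end{proof}

\section{Proofs of Theorems \ref{first} and \ref{second}}

\begin{proof}[Proof of Theorem \ref{first}]
Suppose that no $R$ and $C$ satisfy 1). Then there are surfaces
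$X_n\in\E(\delta,s,n)$ and harmonic differentials $\mu_n$ with
$\|\mu_n\|_\infty=1$ and $\|A_{\mu_n}\|\to0$. Pass to the subsequence of
Lemma~\ref{geometry}. By Lemma~\ref{converge}, for every nonzero
$f\in\mathcal P(Y)$,
\begin{equation}\label{lowA}
\liminf_n\|A_{\mu_n}\|\ge\frac{|\int_Y\mu f|}{\|f\|\,\|1\|}.
\end{equation}
The right-hand side is positive for some $f$, a contradiction. Assertion 2)
follows from Proposition~\ref{duality}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
The upper bound follows from Proposition~\ref{expansion}, applied to a
representative with $\|\mu\|_\infty=\|\zeta\|_T$.

For the lower bound, consider any sequence $X_n,\mu_n$ as in
Section~\ref{limits}, pass to the subsequence of Lemma~\ref{geometry}, and put
$d_n=\dist(B_{\mu_n},\Hh(X_n))$. We claim that for nonzero
$f,h\in\mathcal P(Y)$,
\begin{equation}\label{lowB}
\liminf_nd_n\ge\frac{|D_\mu(f,h)|}
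{\|z^2f\|\,\|h\|+2\|zf\|\,\|zh\|+\|f\|\,\|z^2h\|}.
\end{equation}

Choose harmonic differentials $\nu_n$ with $\|B_{\mu_n}-A_{\nu_n}\|=d_n$.
Since $d_n\le\|B_{\mu_n}\|\le1$, we have $\|A_{\nu_n}\|\le2$.
Theorem~\ref{first} now gives $\|\nu_n\|_\infty\le2C$ for large $n$. For a
bilinear form $F$ on $\Omega(X_n)$ put
$$
L_n(F)=F\big(\omega_n(z^2f),\omega_n(h)\big)
-2F\big(\omega_n(zf),\omega_n(zh)\big)
+F\big(\omega_n(f),\omega_n(z^2h)\big).
$$
By Lemma~\ref{converge}, $L_n(B_{\mu_n})\to D_\mu(f,h)$. On the other hand,
$L_n(A_{\nu_n})=\int\nu_nq_n$, where
$$
q_n=\omega_n(z^2f)\,\omega_n(h)-2\,\omega_n(zf)\,\omega_n(zh)
+\omega_n(f)\,\omega_n(z^2h).
$$
If every $\omega_n$ here is replaced by $\iota_n$, the expression vanishes
identically. By Lemma~\ref{converge} and the Cauchy--Schwarz inequality,
$\|q_n\|_1\to0$. As the symbols $\nu_n$ are uniformly bounded,
$L_n(A_{\nu_n})\to0$. Therefore
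$$
L_n(B_{\mu_n}-A_{\nu_n})\to D_\mu(f,h).
$$
The upper limit of the norms of the functionals $L_n$ is at most the
denominator in (\ref{lowB}). This proves the claim.

If the theorem were false, then, since $\|\zeta\|_T\le\|\mu_\zeta\|_\infty$,
Proposition~\ref{expansion} would give a sequence $X_n\in\E(\delta,s,n)$ and
differentials $\mu_n$ with $d_n\to0$. But by Lemmas \ref{geometry} and
\ref{model} the right-hand side of (\ref{lowB}) is positive for some $f,h$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{geod}]
Take $R$ so large that both theorems hold, with constants $C$ and $c_1$. By
Teichm\"uller's theorem, $X'=X_\mu$ with $\mu=k\bar q/|q|$, where
$0\ne q\in Q(X)$ and $k=\tanh d$. Pairing $\mu$ with $q$ shows that
$\|[\mu]\|_T=k$. By Proposition~\ref{expansion},
$$
\|Z(X')\|\ge\frac kC-\frac{k^2}{1-k},\qquad
\dist\big(Z(X'),\Hh(X)\big)\ge\frac{c_1k^2}2-\frac{k^3}{1-k}.
$$
This gives both inequalities when $r$ is small.

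In genus $2$ every symmetric form belongs to $\Hh(X)$, so
Theorem~\ref{second} forces $g\ge3$. By Theorem~\ref{first}, $X$ is then not
hyperelliptic. Near the Jacobian of such a surface, the closure of the locus
of Jacobians in the Siegel space is the biholomorphic image of a neighbourhood
of $X$ in $\Tg$, see \cite{OS,MO}. A geodesic arc in this locus through the
origin would thus be the image of a curve with a tangent vector $\zeta\ne0$ at
$X$. The second derivative of a geodesic vanishes at the origin. Hence
$\II(\zeta,\zeta)=0$, contrary to Theorem~\ref{second}.
\end{proof}

\section{Proof of Theorem \ref{thick}}

If the theorem is false, then one of its three assertions fails on a sequence
of surfaces $X_n$ with $\lambda_1(X_n)\ge\delta$ and $\sys X_n\to\infty$. The
results of Section~\ref{limits} apply to this sequence with $Y=\D$. On the
disk, $\|z^j\|^2=\pi/(j+1)$.

\smallskip
1) Let $\mu_n$ be the harmonic representatives of vectors for which the
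assertion fails, normalized by $\|\mu_n\|_\infty=1$. Then
$\|A_{\mu_n}\|<1/(3+\varepsilon)$. But (\ref{third}) and (\ref{lowA}) with
$f=1$ give $\liminf\|A_{\mu_n}\|\ge1/3$.

\smallskip
2) With the same normalization, failure of the assertion gives $d_n<1/20$. By
(\ref{disk}) and (\ref{third}) we have $|D_\mu(1,1)|=\pi/9$. So (\ref{lowB})
yields
$$
\liminf_nd_n\ge\frac{\pi/9}{\pi+2\pi/\sqrt3}=\frac1{9+6\sqrt3}>\frac1{20},
$$
a contradiction.

\smallskip
3) Suppose that the Hermitian form $\|A_\zeta\|_{HS}^2$ has an eigenvalue
$t_n$ with respect to $\|\zeta\|_{WP}^2$ such that
$|12\pi t_n-1|>\varepsilon$. Let $\mu_n=\bar\phi_n\rho_n^{-2}$ be a
corresponding eigenvector with $\|\mu_n\|_\infty=1$, and let $e_1,\dots,e_g$
be an orthonormal basis of $\Omega(X_n)$. For every harmonic $\nu$,
$$
\sum_{i,j}A_\nu(e_i,e_j)\,\overline{A_{\mu_n}(e_i,e_j)}=t_n\int_{X_n}\nu\phi_n .
$$
Hence $\sum_{i,j}\overline{A_{\mu_n}(e_i,e_j)}\,e_ie_j=t_n\phi_n$ in $Q(X_n)$.
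We evaluate this identity at $0\in V_n$, identifying differentials with their
coefficients, and take complex conjugates. The result is
\begin{equation}\label{eigen}
A_{\mu_n}(K_n,K_n)=4t_n\mu_n(0),\qquad K_n=\sum_i\overline{e_i(0)}\,e_i .
\end{equation}

The form $K_n$ represents evaluation at $0$ on $\Omega(X_n)$. The mean value
inequality on the disks $V_n$ gives $\limsup\|K_n\|^2\le1/\pi$. By
Lemma~\ref{converge}, $\|\omega_n(1)\|^2\to\pi$, and the coefficient of
$\omega_n(1)$ tends to $1$ locally uniformly, so that
$\langle\omega_n(1),K_n\rangle\to1$. It follows that
$$
\limsup_n\Big\|K_n-\frac1\pi\,\omega_n(1)\Big\|^2
\le\frac1\pi-\frac2\pi+\frac1\pi=0 .
$$
By Lemma~\ref{converge} and (\ref{third}), the left-hand side of the first
equality in (\ref{eigen}) tends to $\pi^{-2}\int_\D\mu=\mu(0)/(3\pi)$. Since
$\mu_n(0)\to\mu(0)\ne0$, we get $t_n\to1/(12\pi)$, contrary to the choice of
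$t_n$. \qed

\section{Random surfaces and the general curve}

It remains to find surfaces of our class in every large genus. We use three
known facts about the measure $\mathbb P_g$.

\smallskip
(i) There is an absolute constant $\delta_0>0$ such that
$\mathbb P_g(\lambda_1\ge\delta_0)\to1$ as $g\to\infty$. This follows from
Mirzakhani's bound for the Cheeger constant \cite[Section 4]{Mir}.

\smallskip
(ii) There is an absolute constant $C_0$ such that
$\limsup_g\mathbb P_g(\sys X<s)\le C_0s^2$ for all small $s>0$
\cite[Section 4]{Mir}.

\smallskip
(iii) For each fixed $R$, condition (b) holds with probability tending to $1$.
Indeed, Monk and Thomas \cite{MoT} prove that for $0<\kappa<1$ a random surface
is $(\kappa\log g)$-tangle-free with probability tending to $1$. They also
show that on an $L$-tangle-free surface the elements of $\Gamma$ moving a given
point by less than $L/2$ lie in one cyclic group.

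\begin{proof}[Proof of Corollary \ref{random}]
Choose a small $s$ with $C_0s^2<\varepsilon/2$. Then choose $R$ so that
Theorems \ref{first} and \ref{second} hold on $\E(\delta_0,s,R)$. By
(i)--(iii), this class has probability at least $1-\varepsilon$ for all large
$g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $g\ge3$ and let $U\subset\Tg$ be the set of non-hyperelliptic surfaces. It
is the complement of a proper complex analytic subset, so it is connected. Let
$\Sigma\subset U$ be the set of surfaces having an asymptotic direction. By
Corollary~\ref{random}, for every large $g$ there is a surface at which the
map $\zeta\mapsto A_\zeta$ is injective and $\II(\zeta,\zeta)\ne0$ for all
$\zeta\ne0$. Hence $\Sigma\ne U$.

On $U$ the period map is a holomorphic immersion, and Siegel's metric is
real-analytic. So in local frames $\II$ is a finite system of complex
quadratic forms in $3g-3$ variables whose coefficients are real-analytic
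functions. By elimination theory, such a system has a nontrivial common zero
if and only if certain polynomials in its coefficients vanish. Thus every
point of $U$ has a connected neighbourhood in which $\Sigma$ is the common zero
set of finitely many real-analytic functions. In particular, $\Sigma$ is
closed in $U$.

By the identity theorem, the interior of $\Sigma$ is also closed in $U$. Since
$U$ is connected and $\Sigma\ne U$, this interior is empty. Locally, then,
$\Sigma$ lies in the zero set of a real-analytic function that is not
identically zero. Hence $\Sigma$ is nowhere dense and has measure zero.
\end{proof}

\end{document}
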